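# The stable Lagrangian self-shrinkers in $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a properly immersed Lagrangian self-shrinker in $\mathbb C^2$ is F-stable under Lagrangian variations if and only if it is a plane, the round cylinder, or the Lee–Wang Möbius band. This is a Lagrangian counterpart of the Colding–Minicozzi classification of stable singularity models. The main step is a classification of all Lagrangian self-shrinking annuli and Möbius bands: each is either a cylinder over an Abresch–Langer curve or one of the examples of Joyce, Lee and Tsui. We assume no symmetry, embeddedness, curvature bound or asymptotic behaviour.

## 1. Introduction

In this paper a *shrinker* is a proper Lagrangian immersion $x:L\to\mathbb C^2$ of a connected surface without boundary that satisfies
$$H=-x^\perp .$$
Shrinkers model the Type I singularities of Lagrangian mean curvature flow. For complete solutions of this equation, properness is equivalent to finite entropy [DX, CZ].

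Three basic examples are the plane $\mathbb R^2$, the cylinder $S^1\times\mathbb R$, and the embedded Möbius band of Lee and Wang [LeW]:
$$\mathcal M=\Big\{\Big(\tfrac1{\sqrt2}e^{2i\theta}\cosh r,\ e^{-i\theta}\sinh r\Big):\theta,r\in\mathbb R\Big\}.$$

Shrinkers are critical points of the Gaussian area. A shrinker is *F-stable* if its only unstable directions are dilations and translations. It is *Lagrangian F-stable* if this holds among Lagrangian variations. Precise definitions are in Section 8. In codimension one, Colding and Minicozzi [CM] classified the stable self-shrinkers and identified them as the generic singularities of the flow.

**Theorem 1.** *A shrinker is Lagrangian F-stable if and only if it is unitarily congruent to $\mathbb R^2$, $S^1\times\mathbb R$ or $\mathcal M$. In particular, an F-stable shrinker is congruent to $\mathbb R^2$ or $\mathcal M$.*

Theorem 1 rests on a classification that does not assume stability. Let $\kappa\ge0$, and let $a(\theta),\phi_1(\theta),\phi_2(\theta)$ solve
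$$\phi_1'=\frac1{2a},\qquad \phi_2'=-\frac{\kappa}{2(1-\kappa a)},\qquad a''=(1+a'^2)(\phi_1'+\phi_2'-1),\tag{1.1}$$
with $a>0$ and $\kappa a<1$. Put
$$x(\theta,t)=\Big(\sqrt{2a(1+\kappa t^2)}\;e^{i\phi_1},\ \ t\sqrt{2(1-\kappa a)}\;e^{i\phi_2}\Big).\tag{1.2}$$
For $\kappa=0$ this is the product of an Abresch–Langer curve [AL] with a line. For $\kappa>0$ it is one of the solutions foliated by hyperbolas found by Joyce, Lee and Tsui [JLT].

**Theorem 2.** *Let $L$ be a shrinker diffeomorphic to an annulus or a Möbius band. Then, after a unitary transformation, its universal cover is parametrized by (1.2).*

**Theorem 3.** *An embedded shrinker with first Betti number $b_1(L;\mathbb R)\le1$ is unitarily congruent to $\mathbb R^2$, $S^1\times\mathbb R$ or $\mathcal M$.*

### Previous results

Most known rigidity theorems for Lagrangian shrinkers impose a pointwise condition. Following Castro and Lerma [CL2], Li and Wang [LiW] characterized the Clifford torus among compact orientable shrinkers by $|A|^2\le2$. Shrinkers have also been classified when they are Hamiltonian stationary [CL1], have constant $|A|$ [CHW], or have constant $|H|$ [LWX]. Topology alone was known to force rigidity when $b_1=0$, since a shrinker with zero Maslov class is a plane [Sm, Nv]. Theorems 2 and 3 treat the next case. Theorem 3 may be compared with Brendle's classification of embedded genus zero shrinkers in $\mathbb R^3$ [B].

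On stability, Li and Zhang [LZ] proved that closed shrinkers with $b_1>1$ are Lagrangian F-unstable. Braxton, T.-K. Lee and Zhu [BLZ] recently proved that $\mathcal M$ is F-stable. T.-K. Lee and Y.-I. Lee [LL] then proved that the plane is the only *orientable* F-stable shrinker, and that $\mathcal M$ is the only F-stable member of the explicit Lee–Wang families. They left the general nonorientable case open. Theorem 1 settles that case, and does so under the weaker hypothesis of Lagrangian F-stability.

We do not address stability under Hamiltonian variations alone, or the uniqueness of the Clifford torus among embedded shrinking tori.

### Method

On an annulus, the Lagrangian angle and its weighted harmonic conjugate are global coordinates. In these coordinates $|x|^2/2$ solves a single autonomous elliptic equation, and Theorem 2 says that the solution separates variables. To prove this we adapt three known ideas: moving planes [GNN], the Gage–Hamilton entropy of a convex curve [GH], and Hopf differentials attached to transitive families of solutions, as in Gálvez–Mira [GM]. The use of weighted Hodge theory in Theorem 1 follows [LZ].

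## 2. Preliminaries

Let $J$ be multiplication by $i$, let $\omega=\langle J\cdot,\cdot\rangle$, and let $\Omega=dz_1\wedge dz_2$. On a shrinker with induced metric $g$, write
$$f=\tfrac12|x|^2,\qquad X=\nabla f=x^T,\qquad h=|H|\le|x|,\qquad \mathcal L=\Delta-\langle X,\nabla\cdot\rangle .$$
The Lagrangian angle is defined locally by $x^*\Omega=e^{i\theta}dA$, and $H=J\nabla\theta$. The form $d\theta$ is globally defined even when $L$ is nonorientable. The shrinker equation is equivalent to $d\theta=\omega(x,dx)$, and it gives the standard identities
$$\Delta f=2-h^2,\qquad \mathcal Lf=2-2f,\qquad \mathcal L\theta=0,\qquad \mathcal L\ell=-\ell\quad(\ell\text{ linear}).\tag{2.1}$$

Shrinkers have quadratic area growth [DX]. This justifies the integrations by parts below in $L^2_f=L^2(e^{-f}dA)$. The second identity in (2.1) gives
$$\int|x|^2\varphi^2e^{-f}\le C\int(|\nabla\varphi|^2+\varphi^2)e^{-f},$$
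so $-\mathcal L$ has discrete spectrum. We denote its first positive eigenvalue by $\lambda_1$. By (2.1), $\lambda_1\le1$.

We use the *similarity principle* [V]: if $|\bar\partial Z|\le C|Z|$ locally on a connected Riemann surface, then either $Z\equiv0$ or the zeros of $Z$ are isolated and have positive index. In particular, the gradient of a nonconstant solution of $\Delta\varphi+\langle V,\nabla\varphi\rangle=0$ has isolated zeros of negative index.

**Lemma 2.1.** *If $\mathcal L\varphi=0$ and $d\varphi\in L^2_f$, then $\varphi$ is constant. If $d\theta$ is exact, then $L$ is a plane.*

*Proof.* Test $\mathcal L\varphi=0$ with a cutoff times $\arctan\varphi$. This gives $\int|\nabla\varphi|^2(1+\varphi^2)^{-1}e^{-f}=0$. If $d\theta$ is exact, it follows that $H=x^\perp=0$. Then $\nabla^2f=g$, so $L$ is isometric to $\mathbb R^2$, and the Gauss equation gives $A=0$. ∎

### The model solutions

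The last equation in (1.1) has the first integral
$$1+a'^2=Ee^{-2a}a(1-\kappa a),\qquad E>0.\tag{2.2}$$
The right side is strictly log-concave in $a$ and tends to zero at both ends of the allowed interval. Hence $a$ is either constant, or periodic with one minimum and one maximum per period. In the second case it is even about each critical point.

For $x=(z_1,z_2)$ as in (1.2) we have $x_\theta=(a'+i)(\phi_1'z_1,\phi_2'z_2)$. Direct computation gives $\omega(x,dx)=d\theta$, $\langle x_\theta,x_t\rangle=0$, and
$$f=a+t^2,\qquad |x_\theta|^2=\tfrac12Ee^{-2a}(1-\kappa a+\kappa t^2),\qquad |x_t|^2=\frac{2(1-\kappa a+\kappa t^2)}{1+\kappa t^2}.\tag{2.3}$$
So $x$ is a Lagrangian immersion. Its Lagrangian angle is $\phi_1+\phi_2+\arg(a'+i)$, and (1.1) shows that
$$\phi_1+\phi_2+\arg(a'+i)=\theta+\text{const}.\tag{2.4}$$
Thus (1.2) satisfies $H=-x^\perp$. We call these immersions *models*.

## 3. A scalar equation

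Suppose that $L$ is oriented. Since $\mathcal L\theta=0$, the form
$$dy=e^{-f}*d\theta$$
is closed. Where $h\neq0$, the functions $(\theta,y)$ are local coordinates, and
$$g=\rho\,(d\theta^2+e^{2f}dy^2),\qquad \rho=h^{-2}.$$

**Lemma 3.1.** *If $L$ is a torus or an annulus, then $h>0$ everywhere. In the annulus case, after a constant is added to $y$, the map $(\theta,y)$ is a diffeomorphism onto $(\mathbb R/T\mathbb Z)\times(-W,W)$ for some $0<T,W<\infty$.*

*Proof.* By Lemma 2.1, $d\theta$ is not exact. Its zeros have negative index, so there are none on a torus.

Let $L$ be an annulus, and let $T>0$ be the period of $d\theta$. Since $\int he^{-f}<\infty$, the coarea formula gives regular values $R_k\to\infty$ with $\int_{|x|=R_k}he^{-f}\to0$. Fix an essential loop. The component of $\{|x|\le R_k\}$ containing it has two essential boundary circles $\gamma_k^\pm$, and $\int_{\gamma_k^\pm}|dy|\to0$. So $y$ is single-valued, and its oscillation on $\gamma_k^\pm$ tends to zero.

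Pass to a subsequence along which the values of $y$ on $\gamma_k^\pm$ converge to limits $y^\pm\in[-\infty,\infty]$. Since $\operatorname{div}(e^f\nabla y)=0$, the maximum principle shows that $y\to y^\pm$ at the two ends and that $y$ lies strictly between these limits. So $y$ is a proper map onto an open interval.

By the maximum principle again, each regular level is a single essential circle. The Poincaré–Hopf theorem, applied between two regular levels, shows that $y$ has no critical points. Finally, $T|y^+-y^-|=\int h^2e^{-f}<\infty$. ∎

Set
$$D_1=\partial_\theta,\quad D_2=e^{-f}\partial_y,\quad b=D_1f,\quad c=D_2f,\quad S=1+b^2+c^2 .$$
Then $[D_1,D_2]=-bD_2$. The vectors $n=hD_1$ and $\tau=hD_2$ are orthonormal, $H=hJn$, and
$$x=h\big((b-i)n+c\tau\big),\qquad \rho=\frac{S}{2f}.\tag{3.1}$$
We have $\mathcal L\varphi=h^2\big(\varphi_{\theta\theta}+(e^{-2f}\varphi_y)_y\big)$. Hence $\mathcal Lf=2-2f$ becomes an equation for $f$ alone:
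$$D_1b+D_2c=2\rho-1-b^2.\tag{3.2}$$
Accordingly, we define $p$ and $q$ by
$$\begin{aligned}D_1b&=\rho-1-b^2+p,& D_2b&=q,\\ D_1c&=-bc+q,& D_2c&=\rho-p.\end{aligned}\tag{3.3}$$

The function $f(\theta,y)$ determines the immersion up to $U(2)$. Indeed, it determines $g$. It also determines the symmetric cubic form $\mathcal C=\langle A(\cdot,\cdot),J\cdot\rangle$, because
$$\nabla^2f=g-h\,\mathcal C(n,\cdot,\cdot),\qquad \mathcal C(\tau,\tau,\tau)=-\mathcal C(n,n,\tau).$$
The Gauss–Weingarten equations then determine the unitary frame $(n,\tau)$ up to $U(2)$, and (3.1) determines $x$.

### A family of Hopf differentials

On a model, put $I=\kappa E$. From (2.3) we obtain
$$dy=\frac{2e^{-t^2}dt}{\sqrt{E+It^2}},\qquad b=a',\qquad c=e^{-a}t\sqrt{E+It^2}.\tag{3.4}$$
Therefore $q=0$ and $D_2c=e^{-2a}(E/2+It^2)$. It follows that $p=-\frac12Ie^{-2a}f$.

Conversely, fix $I\ge0$ and any $(f,b,c)$ with $f>0$. The equation
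$$c^2=(f-a)\Big(Ie^{-2a}f+\frac{1+b^2}{a}\Big)\tag{3.5}$$
has a unique solution $a=a_I(f,b,c)\in(0,f]$, because the right side decreases from $\infty$ to $0$ with negative derivative. This solution is smooth in $(I,f,b,c^2)$ and decreasing in $c^2$. Put
$$E=Ia+\frac{e^{2a}(1+b^2)}a,\qquad t=c\Big(Ie^{-2a}f+\frac{1+b^2}a\Big)^{-1/2}.\tag{3.6}$$
Together with $\kappa=I/E$ and $a'=b$, these data give a point on a model with parameter $I$ at which $(f,b,c)$ takes the prescribed value.

For any solution of (3.2), define
$$Z_I=p+\tfrac12Ie^{-2a_I(f,b,c)}f+iq .$$

**Lemma 3.2.** *Locally, $|(D_1-iD_2)Z_I|\le C|Z_I|$. Hence either $Z_I\equiv0$, or its zeros are isolated and have negative index.*

*Proof.* Applying $[D_1,D_2]=-bD_2$ to $b$ and to $c$ gives
$$D_1q-D_2p=D_2(\rho-b^2)-bq,\qquad D_1p+D_2q=D_1\rho+D_2(bc)+b(\rho-p).$$
By (3.3), the right sides are smooth functions of $(f,b,c,p,q)$. So
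$$(D_1-iD_2)Z_I=\Phi_I(f,b,c,Z_I),$$
where $\Phi_I$ is a smooth function that does not depend on the solution. The models with parameter $I$ have $Z_I\equiv0$ and realize every value of $(f,b,c)$. Hence $\Phi_I(f,b,c,0)=0$, which proves the inequality. Now apply the similarity principle to $\overline{Z_I}$. ∎

## 4. Symmetry and monotonicity

In Sections 4 and 5, $L$ is an annulus with the coordinates of Lemma 3.1. By properness, $f\to\infty$ uniformly as $y\to\pm W$. We write $\oint$ for integration over one period of $\theta$.

Let
$$U(f)=\int_f^\infty\frac{e^{-\xi}}{\xi}\,d\xi,\qquad \Psi'(f)=\frac{e^f}f,\qquad u=U(f),\qquad s=e^{-f}.$$
Equation (3.2) can be written in either of the forms
$$u_{yy}=\big(\Psi(f)\big)_{\theta\theta}+\Psi''(f),\tag{4.1}$$
$$s_{yy}+(s^{-2}s_\theta)_\theta=(1-2\rho)/s.\tag{4.2}$$
Here $\Psi''(f)=e^f(f-1)/f^2$ is an increasing function of $f$.

We use Kato's inequality in the following form. Suppose that $w$ and $\tilde w$ are smooth, have the same sign at each point, and satisfy $w_{yy}+\tilde w_{\theta\theta}=-G$. Then, in the sense of distributions,
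$$\frac{d^2}{dy^2}\oint w_+\,d\theta\ \ge\ -\oint G\,\mathbf 1_{\{w>0\}}\,d\theta.\tag{4.3}$$

The next lemma takes the place of any assumption on the ends.

**Lemma 4.1.** *There are arbitrarily small $\lambda>0$ such that $s\ge\lambda$ wherever $\lambda\le W-y\le2\lambda$.*

*Proof.* Write $d=W-y$ and $G=\Psi''(f)$. Near $y=W$ we have $G>0$. By (4.1), the positive function $\oint u\,d\theta$ is convex there, and it tends to zero. Its derivative is therefore bounded near $W$, so $G$ is integrable near this end. Put
$$\varepsilon=\log(1/\lambda)\iint_{\lambda/4<d<4\lambda}G\,d\theta\,dy .$$
Since $\sum 1/k$ diverges, $\varepsilon\to0$ along a subsequence of $\lambda=16^{-k}$. We work along this subsequence.

*Step 1: $s$ is small only on a small part of each circle.* Let $f_0=\log(1/(4\lambda))$, $u_0=U(f_0)$ and $m(y)=\oint(u_0-u)_+d\theta$. As $\lambda\to0$,
$$u_0\sim\frac{4\lambda}{\log(1/\lambda)},\qquad \Psi''(f_0)\sim\frac1{4\lambda\log(1/\lambda)}.$$
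Since $G\ge\Psi''(f_0)$ on $\{u<u_0\}$, we get $\int_{\lambda/4<d<4\lambda}m\,dy\le C\varepsilon\lambda u_0$. By (4.3), $m''\ge-\oint G\,d\theta$. Hence for $\lambda/2\le d\le3\lambda$,
$$m\le\frac C\lambda\int_{\lambda/4<d<4\lambda}m\,dy+C\lambda\iint_{\lambda/4<d<4\lambda}G\,d\theta\,dy\le C\varepsilon u_0 .$$
Where $s\le2\lambda$ we have $u\le u_0/2$. Therefore
$$|\{\theta:s(\theta,y)\le2\lambda\}|\le C\varepsilon\qquad\text{for }\lambda/2\le d\le3\lambda.\tag{4.4}$$

*Step 2: the pointwise bound.* Suppose that $s<\lambda$ at some point with $\lambda\le d\le2\lambda$. On $\{\lambda/2\le d\le3\lambda\}$, let
$$\delta=\min\{d-\lambda/2,\ 3\lambda-d,\ \lambda/2\},$$
and let $\delta/s$ attain its maximum at $(\theta_0,y_0)$. The maximum exceeds $1/2$, so $s_0=s(\theta_0,y_0)$ satisfies $s_0<2\delta(y_0)\le\lambda$. For $|y-y_0|\le s_0/4$ we have $\delta\ge\delta(y_0)/2$, and hence $s\ge s_0/2$.

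Define $\tilde s(\theta,\eta)=s(\theta,y_0+s_0\eta)/s_0$ for $|\eta|\le1/4$. Then $\tilde s\ge1/2$, and (4.2) gives $\tilde s_{\eta\eta}+(\tilde s^{-2}\tilde s_\theta)_\theta\le2$. So $v=(2-\tilde s)_+$ is a weak solution of
$$v_{\eta\eta}+(\mathsf a\,v_\theta)_\theta\ge-2\cdot\mathbf 1_{\{v>0\}},\qquad \mathsf a=\min(\tilde s,2)^{-2}\in[\tfrac14,4].$$
By (4.4), the set $\{v>0\}$ has area at most $C\varepsilon$. The local boundedness estimate [GT, Theorem 8.17] gives $1=v(\theta_0,0)\le C\sqrt\varepsilon$. This is false for small $\varepsilon$. ∎

**Proposition 4.2.** *We have $f(\theta,-y)=f(\theta,y)$, and $f_y>0$ for $y>0$.*

*Proof.* For $0<\mu<W$, let $f^\mu(\theta,y)=f(\theta,2\mu-y)$ on $\{\mu\le y<W\}$. This function is bounded. Put $w=U(f)-U(f^\mu)$. By (4.1),
$$w_{yy}+(\mathsf bw)_{\theta\theta}+Vw=0,$$
where $\mathsf b>0$ and $V$ are the smooth difference quotients defined by
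$$\mathsf bw=\Psi(f^\mu)-\Psi(f),\qquad Vw=\Psi''(f^\mu)-\Psi''(f).$$
Moreover $w=0$ at $y=\mu$, and $w<0$ near $y=W$. By Cauchy's mean value theorem, $V=e^{2\xi}(\xi^2-2\xi+2)/\xi^2$ for some $\xi$ between $f$ and $f^\mu$.

First take $\mu=W-\lambda$, with $\lambda$ small and as in Lemma 4.1. On $\{w>0\}$ we have $1\le f<f^\mu\le\log(1/\lambda)$, so $V\le\lambda^{-2}$ there. By (4.3), $m=\oint w_+d\theta$ satisfies $m''+\lambda^{-2}m\ge0$. It vanishes at both ends of an interval of length $\lambda$. Wirtinger's inequality forces $m=0$, so $f\ge f^\mu$.

Whenever $f\ge f^\mu$ for some $\mu>0$, the strong maximum principle gives $f>f^\mu$ for $y>\mu$, and Hopf's lemma gives $f_y>0$ at $y=\mu$. The inequality then persists for nearby values of $\mu$. It does so near $y=\mu$ because $f_y>0$, near $y=W$ because $f\to\infty$, and in between by compactness.

Hence the inequality holds for all $\mu\in(0,W-\lambda]$. Since $\lambda$ can be arbitrarily small, $f_y>0$ for all $y>0$. Letting $\mu\to0$ gives $f(\theta,y)\ge f(\theta,-y)$ for $y>0$. The same argument at the other end gives the reverse inequality. ∎

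We call the circle $\{y=0\}$ the *core*. On the core, $c=q=0$.

## 5. Proof of Theorem 2

**Lemma 5.1.** *Either $p\equiv q\equiv0$, or $p<0$ at some point of the core.*

*Proof.* Consider the 1-form
$$\zeta=\frac{p\,d\theta+q\,e^fdy}{S}=\frac{db+(1+b^2)d\theta}{S}-\frac{d\theta}{2f}.\tag{5.1}$$
Let $\sigma=d\theta\wedge e^fdy$. From (3.3),
$$\tfrac12dS\wedge\big(db+(1+b^2)d\theta\big)=\big(c(p^2+q^2-\rho^2)-Sbq\big)\sigma .$$
Also $db\wedge d\theta=-q\sigma$ and $df\wedge d\theta=-c\sigma$. Using $S=2f\rho$, we obtain
$$d\zeta=-\frac{2c(p^2+q^2)}{S^2}\,\sigma.\tag{5.2}$$

For $F>\max_{\rm core}f$, Proposition 4.2 shows that $\gamma_F=\{f=F,\ y>0\}$ is a graph over $\theta$. Define
$$\mathcal E(F)=\int_{\gamma_F}\log h\,d\theta .$$
By (3.1) and (3.3), $D_2\log h=(cp-bq)/S$. Along $\gamma_F$ we have $e^fdy=-(b/c)\,d\theta$, so $\zeta=c^{-1}(D_2\log h)\,d\theta$ there. Stokes' theorem and (5.2) now give
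$$\mathcal E'(F)=\int_{\gamma_F}\zeta=\int_{\rm core}\frac pS\,d\theta+\int_{\{y>0,\ f<F\}}\frac{2c(p^2+q^2)}{S^2}\,\sigma.\tag{5.3}$$

Since $c>0$ for $y>0$, the function $\mathcal E$ is convex. On the other hand, $h^2\le2f$ gives $\mathcal E(F)\le\frac T2\log(2F)$. Hence $\mathcal E'\le0$ everywhere. If $p\ge0$ on the core, (5.3) forces $p=q=0$ for $y>0$, and then everywhere by symmetry. ∎

**Proposition 5.2.** *There is $I\ge0$ such that $Z_I\equiv0$.*

*Proof.* If $p\equiv q\equiv0$, take $I=0$. Otherwise Lemma 5.1 shows that
$$I=\max_{\rm core}\big(-2pe^{2f}/f\big)$$
is positive. On the core $a_I=f$. So $Z=Z_I$ is real and nonnegative on the core, and vanishes at some point of it. Suppose that $Z\not\equiv0$.

With $a,E,t$ given by (3.5) and (3.6), define on $\{y\ge0\}$
$$Y=y+B(f,b,c),\qquad B=\int_t^\infty\frac{2e^{-r^2}dr}{\sqrt{E+Ir^2}} .$$
By (3.4), $Y$ is the value of $y$ at which the tangent model with parameter $I$ blows up. In particular, $Y$ is constant on each such model.

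We claim that for $c\ge0$,
$$B_c<0,\qquad 0<B\le e^{-f}\sqrt{\pi f}.\tag{5.4}$$
The substitution $\xi=a+r^2$ gives $B=\int_f^\infty e^{-\xi}\,\Pi(\xi)^{-1/2}d\xi$, where
$$\Pi(\xi)=Ie^{-2a}\xi(\xi-f)+\frac\xi f\,c^2+\Big(\frac\xi f-1\Big)(1+b^2).$$
The bound on $B$ follows from $\Pi\ge\xi/f-1$. For $c>0$ we have $a_c\le0$, so $\Pi_c>0$ and $B_c<0$. At $c=0$ we have $a_c=E_c=0$ and $t_c>0$, so again $B_c<0$. This proves (5.4).

Now differentiate $Y$ using (3.3). The result is affine in $(p,q)$, and it vanishes when $Z=0$ because $Y$ is constant on models. Reading off the coefficients gives
$$(D_1+iD_2)Y=(B_b-iB_c)\,Z.\tag{5.5}$$
By (5.4), the factor $B_b-iB_c$ lies in the open upper half-plane. Applying $D_1-iD_2$ and using Lemma 3.2, we find that locally $|\Delta Y|\le C|\nabla Y|$, up to and including the core. So $Y$ obeys the strong maximum principle and Hopf's lemma.

The function $Y$ is nonconstant, and it tends to $W$ as $y\to W$ by (5.4). On the core, $D_2Y=-B_cZ\ge0$. Hence $Y$ attains a maximum neither in the interior nor on the core. It follows that $Y<W$ everywhere.

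Choose a regular value of $Y$ between $\max_{\rm core}Y$ and $W$. Its level set is compact and separates the core from the end, so it contains an embedded essential circle $\Gamma$. The gradient of $Y$ is normal to $\Gamma$. It therefore has winding number zero along $\Gamma$ relative to the frame $(D_1,D_2)$. By (5.5), $Z$ has winding number zero along $\Gamma$.

Since $Z(\theta,-y)=\overline{Z(\theta,y)}$, the same holds along the mirror image of $\Gamma$. So the zeros of $Z$ between these two circles have total index zero. But there is a zero on the core, and by Lemma 3.2 every zero has negative index. This is a contradiction. ∎

*Proof of Theorem 2.* Passing to the orientation cover, we may assume that $L$ is an annulus. When $Z_I\equiv0$, the equations $D_1f=b$, $D_2f=c$ and (3.3) express all first derivatives of $(f,b,c)$ in terms of $(f,b,c)$.

Take the model with parameter $I$ that has the same $(f,b,c)$ at one point of the core. By uniqueness for ordinary differential equations, the two functions $f$ agree along the core and then along each line $\theta=\text{const}$. Their intervals of definition in $y$ coincide, because both functions blow up at the endpoints. Since $f$ determines the immersion up to $U(2)$, the theorem follows. ∎

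## 6. The closing condition and Theorem 3

**Lemma 6.1.** *Let $a$ be a nonconstant solution of (1.1), and let $\Phi$ be the increase of $\phi_1$ over one minimal period of $a$. Then $\Phi>\pi$ and $\Phi\ne2\pi$.*

*Proof.* Use $\phi=\phi_1$ as the variable and put $v=1/(2a)$. Then (2.2) becomes
$$v_\phi^2=G(v)-4v^2,\qquad G(v)=Ee^{-1/v}(2v-\kappa).$$
Here $G''(v)=2Ee^{-1/v}v^{-3}(1+\kappa-\kappa a)>0$. The function $\psi=v_\phi$ solves $\psi_{\phi\phi}+(4-G''/2)\psi=0$. By Sturm comparison, its consecutive zeros are more than $\pi/2$ apart. Hence $\Phi>\pi$.

Suppose that $\Phi=2\pi$. Then $w=\sqrt{2a}\,e^{i\phi}$ has the same period as $a$, and $w'=(a'+i)w/(2a)$. Differentiating with (1.1) and (2.2) gives
$$w''=-Vw,\qquad \big((a'-i)w\big)'=2\beta(a)Vw,$$
where
$$V=\tfrac14Ee^{-2a}(2+\kappa-2\kappa a)>0,\qquad \beta(a)=1-a-\frac{\kappa}{2+\kappa-2\kappa a}.$$
Integrating over a period, we get $\int(\beta(a)-\beta_0)Vw\,d\theta=0$ for every constant $\beta_0$.

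Normalize $\phi$ to vanish at a minimum of $a$. Then $a$ is even in $\phi$ and strictly increasing on $(0,\pi)$, while $\beta$ is strictly decreasing. Let $\beta_0$ be the value of $\beta(a)$ at $\phi=\pi/2$. Then $(\beta(a)-\beta_0)\cos\phi$ is positive almost everywhere, which contradicts the vanishing of the integral. ∎

**Proposition 6.2.** *Let $L$ be a shrinking annulus or Möbius band. If $L$ is embedded, or if $\lambda_1=1$, then $L$ is congruent to $S^1\times\mathbb R$ or $\mathcal M$.*

*Proof.* By Theorem 2, $L$ is a quotient of a model. Deck transformations act freely and preserve $f$, $d\theta$ and $\pm dy$. So a generator has the form $(\theta,t)\mapsto(\theta+T_0,\pm t)$ with $T_0>0$.

This generator also preserves $x$. Hence $a$ is $T_0$-periodic, and over this period $\phi_1$ increases by $2\pi k$ and $\phi_2$ decreases by $\pi l$, for integers $k\ge1$ and $l\ge0$. By (2.4), $T_0=(2k-l)\pi$.

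If $L$ is embedded, the curve $t=0$ is a simple closed curve in $\mathbb C\setminus\{0\}$, so $k=1$. If $\lambda_1=1$, then $\operatorname{Re}z_1$ is a first nonconstant eigenfunction with $2k$ nodal domains, so $k=1$ by Courant's theorem.

If $a$ were nonconstant, we would have $\Phi=2\pi/j$ for some positive integer $j$, contrary to Lemma 6.1. So $a$ is constant, and $a=T_0/(4\pi)=(2-l)/4$. If $l=0$, then $a=1/2$ and $\kappa=0$, which is the cylinder. If $l=1$, then $a=1/4$ and $\kappa=4/3$, which is $\mathcal M$. ∎

*Proof of Theorem 3.* If $b_1=0$, apply Lemma 2.1. A surface with $b_1=1$ is an annulus, a Möbius band or a Klein bottle. The Klein bottle has no Lagrangian embedding in $\mathbb C^2$ [Sh, Nm]. Proposition 6.2 covers the other two cases. ∎

## 7. Immersed Klein bottles

Immersed shrinking Klein bottles exist, so Theorem 1 needs a separate argument for them.

**Proposition 7.1.** *On a shrinking Klein bottle, the periods of $d\theta$ form the group $N\pi\mathbb Z$ with $N\ge3$, and $\lambda_1\le8/N^2<1$.*

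*Proof.* The periods form a group $N\pi\mathbb Z$, with $N\ge1$ by Lemma 2.1. By Lemma 3.1, $h>0$ on the orientation cover, which is a torus. The form $\zeta$ in (5.1) does not depend on the orientation, so it descends to $L$.

*Step 1: $\zeta$ is nowhere a nonpositive multiple of $d\theta$.* Otherwise $q=0$ and $p\le0$ at some point. At that point, $Ie^{-2a_I}$ takes every value in $[0,\infty)$ as $I$ varies. So some $Z_I$ has a zero. On a torus the indices of the zeros sum to zero, so $Z_I\equiv0$ by Lemma 3.2. Then $D_2D_2f=\rho-p>0$ everywhere, which is impossible at a maximum of $f$.

*Step 2: $N\ge3$.* By Step 1 there is a vector field $e$ on $L$ with $d\theta(e)>0$ and $\zeta(e)>0$: take the sum of the unit vectors dual to these two forms. The map $\theta:L\to\mathbb R/N\pi\mathbb Z$ is a fibration with connected circle fibres. The return map of $e$ to a fibre reverses orientation, so it has a fixed point. This gives a closed orbit $\gamma$ with $\int_\gamma d\theta=N\pi$. The orbit reverses the orientation of $L$, so $N$ is odd.

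Consider the Lagrangian planes $\Lambda=\operatorname{span}(x,\tau)$. By (3.1), their Lagrangian angle is $\Theta=\theta+\arg(b-i)$. So along $\gamma$ they form a loop of Maslov index $N$.

The derivative of a family of Lagrangian planes is the quadratic form $v\mapsto\omega(v,dv)$, and its trace is $d\Theta$. In the basis $(x,\tau)$ this form is diagonal, with entries $d\theta$ and $\zeta'=\omega(\tau,d\tau)$. Computing the trace with (3.1) gives
$$d\theta+\frac{db}{1+b^2}=\frac{\rho\,d\theta+S\zeta'}{1+b^2}.$$
Hence $\zeta'=\zeta$, and the loop $\Lambda|_\gamma$ has positive definite derivative.

The Maslov index of such a loop $(\Lambda_s)_{0\le s\le1}$ equals $\sum_{0\le s<1}\dim(\Lambda_s\cap\Lambda_0)$ [RS]. The term $s=0$ alone contributes $2$. Since $N$ is odd, $N\ge3$.

*Step 3: the eigenvalue bound.* Let $\alpha=2/N$ and $v=e^{i\alpha\theta}$, which is a function on $L$. Write $\langle\cdot\rangle$ for the average with respect to $e^{-f}dA$, and put $m=\langle v\rangle$. Since $\mathcal Lv=-\alpha^2h^2v$, we have $\langle h^2v\rangle=0$. For $\varphi=1-\bar mv$, integration by parts gives
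$$\begin{aligned}0\le\big\langle|\nabla\varphi-\varphi X|^2\big\rangle&=\big\langle|\nabla\varphi|^2+(2-h^2)|\varphi|^2\big\rangle\\&=2(1-|m|^2)-\big(1+(1-\alpha^2)|m|^2\big)\langle h^2\rangle .\end{aligned}$$
Thus $\langle h^2\rangle\le2(1-|m|^2)$, and
$$\langle|\nabla v|^2\rangle=\alpha^2\langle h^2\rangle\le2\alpha^2\langle|v-m|^2\rangle .$$
Hence $\lambda_1\le2\alpha^2=8/N^2$. ∎

## 8. Stability

### Definitions

Identify a normal field $J\alpha^\sharp$ with the 1-form $\alpha$. Lagrangian variations correspond to closed forms. Dilation corresponds to $d\theta$, and translations correspond to the forms $d\ell$ with $\ell$ linear.

Let $\delta_f$ be the adjoint of $d$ in $L^2_f$. On a shrinker, $(\operatorname{Ric}+\nabla^2f)_{ij}=g_{ij}-\mathcal C_{ikl}\mathcal C_{jkl}$. By the Weitzenböck formula, the second variation of $\int e^{-f}$ is therefore
$$Q(\alpha)=\int\big(|d\alpha|^2+|\delta_f\alpha|^2-2|\alpha|^2\big)e^{-f};$$
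see [LZ]. We take its natural domain $\mathcal D$, consisting of the smooth forms with $\alpha,d\alpha,\delta_f\alpha\in L^2_f$.

The shrinker is **F-stable** if $Q(\alpha)\ge0$ for every $\alpha\in\mathcal D$ that is orthogonal to $d\theta$ and to all $d\ell$. Compactly supported forms are dense in $\mathcal D$, so this agrees with the usual definition [CM, LLu].

The shrinker is **Lagrangian F-stable** if the same inequality holds for all such $\alpha$ that are closed. Like the dilation itself, these variations need not have compact support.

Let $\mathcal H$ be the space of $L^2_f$ forms with $d\alpha=\delta_f\alpha=0$. It contains $d\theta$. Lagrangian F-stability implies
$$\mathcal H=\mathbb R\,d\theta\qquad\text{and}\qquad\lambda_1=1.\tag{8.1}$$
Indeed, every $\alpha\in\mathcal H$ is orthogonal to all $d\ell$ and has $Q(\alpha)=-2\|\alpha\|^2$. If $-\mathcal L\varphi=\lambda\varphi$ with $0<\lambda<1$, then $d\varphi$ is orthogonal to $d\theta$ and to all $d\ell$, and $Q(d\varphi)=\lambda(\lambda-2)\|\varphi\|^2<0$.

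### Harmonic forms detect all of the homology

With no control on the ends, this requires an argument. We first show that an end cannot be cut off by very short curves. Write $r=|x|$.

**Lemma 8.1.** *There is $c_0>0$ such that $\int_{\partial O}r\ge c_0$ for every unbounded connected open set $O\subset L\cap\{r>3\}$ with smooth boundary.*

*Proof.* Let $R=\inf_Or$, and let $P$ be the length of $\partial O$, which we may assume finite. For $r\ge3$,
$$\operatorname{div}(r^{-4}X)=-\frac{2+h^2}{r^4}+\frac{4h^2}{r^6}\le-\frac{1+h}{r^4}.$$
Integrate over $O$. Quadratic area growth removes the term at infinity, so $\int_O(1+h)r^{-4}\le PR^{-3}$. Hence
$$\int_{O\cap\{r<R+3\}}(1+h)\le CRP .$$

Choose a generic $R'\in(R+2,R+3)$ for which $O\cap\{r=R'\}$ has length at most $CRP$. Since $O$ is connected and unbounded, some component $M$ of $\overline O\cap\{r\le R'\}$ has extrinsic diameter at least $1$. Every compact connected immersed surface satisfies
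$$\operatorname{diam}M\le C\Big(\int_M|H|+\operatorname{length}(\partial M)\Big);$$
see [Mi]. Rounding the corners of $M$ and applying this bound gives $1\le CRP\le C\int_{\partial O}r$. ∎

**Lemma 8.2.** *Let $\beta$ be a smooth compactly supported 1-form. Suppose that $d\chi_k\to\beta$ in $L^2(e^{+f}dA)$ with $\chi_k\in C_c^\infty(L)$. Then $\beta=d\chi$ for some $\chi\in C_c^\infty(L)$.*

*Proof.* For compact $L$ this follows from the Poincaré inequality. Otherwise choose a regular value $R>3$ with $\operatorname{supp}\beta\subset\{r<R\}$. The set $\{r>R\}$ has finitely many components. Let $O$ be an unbounded one. We claim that $\chi_k\to0$ in $L^2_{\rm loc}(O)$.

Suppose not. We have $\int_Oe^f|d\chi_k|^2\to0$. By the local Poincaré inequality, after passing to a subsequence and multiplying by bounded constants, $\chi_k\to1$ in $H^1_{\rm loc}(\overline O)$. Fix $\eta\in C_c^\infty(L)$ equal to $1$ near $\partial O$, and put $\psi_k=(1-\eta)(1-\chi_k)$ on $O$. Then
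$$\int_Or|d\psi_k|\le\Big(\int_Or^2e^{-f}\Big)^{1/2}\Big(\int_Oe^f|d\psi_k|^2\Big)^{1/2}\longrightarrow0 .$$

However, $\psi_k$ vanishes near $\partial O$ and equals $1$ outside a compact set. So $\{\psi_k>t\}$ has an unbounded component for each $t\in(0,1)$. Lemma 8.1 and the coarea formula give $\int_Or|d\psi_k|\ge c_0$. This contradiction proves the claim.

The Poincaré inequality now shows that $\chi_k$ converges in $H^1_{\rm loc}(L)$ to a primitive $\chi$ of $\beta$. This primitive vanishes on every unbounded component of $\{r>R\}$, so it has compact support. ∎

**Proposition 8.3.** *Every nonzero class in $H_1(L;\mathbb R)$ pairs nontrivially with some element of $\mathcal H$.*

*Proof.* By lifting cycles to the orientation cover and averaging forms, we may assume that $L$ is oriented. Let $\beta$ be a compactly supported closed 1-form that is Poincaré dual to the class. In $L^2(e^fdA)$, let $\beta_0$ be the component of $\beta$ orthogonal to $dC_c^\infty(L)$. By Lemma 8.2, $\beta_0\ne0$.

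We have $d\beta_0=0$ and $d(e^f*\beta_0)=0$, so $\beta_0$ is smooth. The form $\alpha=e^f*\beta_0$ belongs to $\mathcal H$, and $\int\beta\wedge\alpha=\int e^f|\beta_0|^2\neq0$. ∎

### Proof of Theorem 1

Let $L$ be Lagrangian F-stable. By (8.1) and Proposition 8.3, $b_1(L)\le1$ and $\lambda_1=1$. If $b_1=0$, then $L$ is a plane by Lemma 2.1. Proposition 7.1 excludes the Klein bottle. In the remaining cases, Proposition 6.2 shows that $L$ is $S^1\times\mathbb R$ or $\mathcal M$.

Conversely, let $L$ be one of these three surfaces. By Lemma 2.1, $\mathcal H$ injects into $H^1(L;\mathbb R)$, so $\mathcal H=\mathbb R\,d\theta$. Since $\mathcal L$ has a spectral gap, a closed form in $\mathcal D$ that is orthogonal to $d\theta$ equals $d\varphi$ for some $\varphi\in L^2_f$. It therefore suffices to check that every eigenfunction of $-\mathcal L$ with eigenvalue less than $2$ is constant or linear. For the plane and the cylinder this follows from the Hermite–Fourier expansion.

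For $\mathcal M$, stability is known from [BLZ], and it can also be checked directly. Use the parameters $(\theta,r)$ of the introduction, in which the metric is $(2+3\sinh^2r)(d\theta^2+\frac12dr^2)$. Let $\lambda_{m,j}$ be the eigenvalue of the separated eigenfunction $e^{\pm im\theta}\varphi(r)$ for which $\varphi$ has $j$ zeros. It increases with $m$ and with $j$, and the eigenfunction descends to $\mathcal M$ exactly when $m+j$ is even.

The eigenfunctions $1$, $z_1$, $z_2$, $|x|^2-2$ and $z_1\bar z_2$ give
$$\lambda_{0,0}=0,\qquad \lambda_{2,0}=\lambda_{1,1}=1,\qquad \lambda_{0,2}=\lambda_{3,1}=2 .$$
Moreover,
$$-\frac{\mathcal L(z_1^2)}{z_1^2}=2+\frac{8-4\tanh^2r}{2+3\sinh^2r}>2 .$$
So $\cosh^2r$ is a positive supersolution in the mode $m=4$, and $\lambda_{4,0}\ge2$. By monotonicity in $m$ and $j$, all remaining eigenvalues on $\mathcal M$ are at least $2$.

Finally, F-stability implies Lagrangian F-stability, and the cylinder is not F-stable. Indeed, if $t$ is the coordinate along its axis, then $t\,d\theta$ is orthogonal to $d\theta$ and to all $d\ell$, and $Q(t\,d\theta)=\int(1-2t^2)e^{-f}<0$. This proves the last assertion. ∎

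## References

[AL] U. Abresch, J. Langer, *The normalized curve shortening flow and homothetic solutions*, J. Differential Geom. 23 (1986).

[B] S. Brendle, *Embedded self-similar shrinkers of genus 0*, Ann. of Math. 183 (2016).

[BLZ] Braxton, T.-K. Lee, Zhu, work on the F-stability of the Möbius shrinker (2026), as quoted in [LL, §1].

[CHW] Q.-M. Cheng, H. Hori, G. Wei, *Complete Lagrangian self-shrinkers in $\mathbf R^4$*, arXiv:1802.02396.

[CL1] I. Castro, A. M. Lerma, *Hamiltonian stationary self-similar solutions for Lagrangian mean curvature flow in the complex Euclidean plane*, Proc. Amer. Math. Soc. 138 (2010).

[CL2] I. Castro, A. M. Lerma, *The Clifford torus as a self-shrinker for the Lagrangian mean curvature flow*, Int. Math. Res. Not. (2014).

[CM] T. H. Colding, W. P. Minicozzi II, *Generic mean curvature flow I: generic singularities*, Ann. of Math. 175 (2012).

[CZ] X. Cheng, D. Zhou, *Volume estimate about shrinkers*, Proc. Amer. Math. Soc. 141 (2013).

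[DX] Q. Ding, Y. L. Xin, *Volume growth, eigenvalue and compactness for self-shrinkers*, Asian J. Math. 17 (2013).

[GH] M. Gage, R. S. Hamilton, *The heat equation shrinking convex plane curves*, J. Differential Geom. 23 (1986).

[GM] J. A. Gálvez, P. Mira, *Uniqueness of immersed spheres in three-manifolds*, J. Differential Geom. 116 (2020).

[GNN] B. Gidas, W.-M. Ni, L. Nirenberg, *Symmetry and related properties via the maximum principle*, Comm. Math. Phys. 68 (1979).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[JLT] D. Joyce, Y.-I. Lee, M.-P. Tsui, *Self-similar solutions and translating solitons for Lagrangian mean curvature flow*, J. Differential Geom. 84 (2010).

[LeW] Y.-I. Lee, M.-T. Wang, *Hamiltonian stationary shrinkers and expanders for Lagrangian mean curvature flows*, J. Differential Geom. 83 (2009).

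[LiW] H. Li, X. Wang, *New characterizations of the Clifford torus as a Lagrangian self-shrinker*, J. Geom. Anal. 27 (2017).

[LL] T.-K. Lee, Y.-I. Lee, *Stability of Lagrangian shrinking surfaces*, arXiv:2612.09721.

[LLu] Y.-I. Lee, Y.-K. Lue, *The stability of self-shrinkers of mean curvature flow in higher co-dimension*, Trans. Amer. Math. Soc. 367 (2015).

[LWX] Z. Li, G. Wei, C. Xing, *Rigidity theorems of complete self-shrinkers in the Euclidean space*, arXiv:2610.29842.

[LZ] J. Li, Y. Zhang, *Lagrangian F-stability of closed Lagrangian self-shrinkers*, J. Reine Angew. Math. 733 (2017).

[Mi] T. Miura, *A diameter bound for compact surfaces and the Plateau–Douglas problem*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 23 (2022).

[Nm] S. Nemirovski, *Lagrangian Klein bottles in $\mathbb R^{2n}$*, Geom. Funct. Anal. 19 (2009).

[Nv] A. Neves, *Singularities of Lagrangian mean curvature flow: zero-Maslov class case*, Invent. Math. 168 (2007).

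[RS] J. Robbin, D. Salamon, *The Maslov index for paths*, Topology 32 (1993).

[Sh] V. Shevchishin, *Lagrangian embeddings of the Klein bottle and combinatorial properties of mapping class groups*, Izv. Math. 73 (2009).

[Sm] K. Smoczyk, *The Lagrangian mean curvature flow*, Habilitation thesis, Leipzig, 2000.

[V] I. N. Vekua, *Generalized Analytic Functions*, Pergamon, 1962.
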